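# On the realization of all degenerate blow-up profiles for the semilinear heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the semilinear heat equation with a power nonlinearity, in any dimension. We show that every behavior in Velázquez's classification, degenerate or not, is achieved by a solution which blows up at a single point. The final profile can also be prescribed. Any polynomial with an isolated zero of order at least four, positive near that zero, is allowed, and it may be combined with logarithmic directions. Conversely, in the subcritical range, the final profile at an isolated flat blow-up point is always given by such a polynomial, provided that it is bounded by a negative power of the distance.

## 1. Introduction

We study the equation
$$\partial_t u=\Delta u+|u|^{p-1}u,\qquad x\in\mathbb R^N,\quad u(0)\in L^\infty(\mathbb R^N),\tag{1.1}$$
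with $p>1$. Suppose that $u$ blows up at time $T$ and that the origin is a blow-up point. The similarity variables are
$$w(y,s)=(T-t)^{\frac1{p-1}}u(x,t),\qquad y=\frac{x}{\sqrt{T-t}},\qquad s=-\log(T-t).\tag{1.2}$$
In the Sobolev subcritical range
$$(N-2)p<N+2,\tag{1.3}$$
the function $w$ is bounded and, up to a change of sign, it converges to $\kappa=(p-1)^{-\frac1{p-1}}$ (Giga and Kohn [8]; Giga, Matsui and Sasayama [9]).

The next term was classified by Velázquez [20]; see also Filippas and Kohn [6] and Filippas and Liu [7]. Unless $u$ is independent of $x$, one of the following holds as $s\to\infty$, locally uniformly and in $L^2_\rho$, where $\rho=e^{-|y|^2/4}$:

- either, after a rotation and for some $l\in\{1,\dots,N\}$,
$$w-\kappa\sim-\frac{\kappa}{4ps}\sum_{i=1}^l(y_i^2-2);\tag{1.4}$$
- or, for some even $m\ge4$ and some nonzero nonnegative form $B$ of degree $m$,
$$w-\kappa\sim-e^{-(\frac m2-1)s}\,(e^{-\Delta}B)(y).\tag{1.5}$$

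Here $e^{-\Delta}=\sum_k(-\Delta)^k/k!$ replaces each power $y_i^j$ by the Hermite polynomial $h_j(y_i)$. In case (1.5) the blow-up point is called *flat*. The behavior is *degenerate* if $l<N$ in (1.4), or if $B$ has a nonzero real zero in (1.5). A non-degenerate blow-up point is isolated [19].

Which of these behaviors occur, and which ones occur at an isolated blow-up point?

### 1.1. Earlier work on the existence question

Solutions obeying (1.4) with $l=N$ were constructed by Bricmont and Kupiainen [2] and by Merle and Zaag [14]. Flat solutions in one dimension are due to Herrero and Velázquez [11] for $m=4$ and to [2] for all $m$; see also [5]. Amadori [1] constructed unstable patterns, with many collapsing maxima, in open subsets of $\mathbb R^N$.

Degenerate behaviors are easily obtained from solutions which depend on fewer variables or which blow up on a sphere (see [4] for a flat example), but the blow-up point is then not isolated. In the supercritical range, Merle, Raphaël and Szeftel [13] obtained anisotropic single point blow-up around a nonconstant self-similar solution.

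The closest work is that of Merle and Zaag [17], who answered a question of Matano. For $N=2$, $B=y_1^2y_2^2$ and $\delta$ large, they constructed a solution blowing up only at the origin, with
$$u(x,T)\sim\Big[\frac{(p-1)^2}{\kappa}\big(x_1^2x_2^2+\delta(x_1^6+x_2^6)\big)\Big]^{-\frac1{p-1}}\quad\text{as }x\to0.\tag{1.6}$$
They also list, without separate proofs, other profiles within reach of their method. These are the positive definite forms, and certain products completed by $\delta\sum x_i^{m+2}$ with $\delta$ large. To our knowledge, the question has remained open for a general degenerate form $B$, and no isolated blow-up point was known to obey (1.4) with $l<N$.

### 1.2. Main results

Let $0\le l\le N-1$ and write $x=(x',z)\in\mathbb R^l\times\mathbb R^{N-l}$. Let $g$ and $\gamma$ be $C^\infty$ near $0\in\mathbb R^{N-l}$, with values in $\mathbb R$ and $\mathbb R^l$. We assume that, for some $c,C,L>0$ and small $z$,
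$$c|z|^L\le g(z)\le C|z|^4,\qquad|\gamma(z)|\le C|z|^2.\tag{1.7}$$
By the Łojasiewicz inequality, the lower bound holds for every polynomial or analytic $g$ which is positive for small $z\ne0$. For small $\xi\in\mathbb R^l$ and $\sigma\ge0$, set
$$\Lambda(\xi,\sigma)=\sigma+\frac{p-1}{8p}\,\frac{|\xi|^2}{|\log|\xi||}.$$
When $l=0$, the objects $x'$, $\xi$ and $\gamma$ are absent, and $\Lambda=\sigma$.

**Theorem 1 (Single point blow-up with a prescribed profile).** *Let $p>1$ satisfy $(l-2)p<l+2$, and assume (1.7). For every small $T>0$, equation (1.1) has a positive solution, with smooth initial data of Gaussian decay, which blows up at time $T$, only at the origin, and has the following properties.*

*(i) (Inner profile) If $l\ge1$, then (1.4) holds. If $l=0$, then (1.5) holds, where $\frac{p-1}\kappa B$ is the first nonzero homogeneous part of the Taylor series of $g$.*

*(ii) (Space-time profile) As $(x,t)\to(0,T)$,*
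$$u(x,t)\sim\kappa\,\Lambda\big(x'-\gamma(z),\,T-t+g(z)\big)^{-\frac1{p-1}}.$$

*(iii) (Final profile) The limit $u(x,T)$ exists locally uniformly on $\mathbb R^N\setminus\{0\}$, and*
$$u(x,T)\sim\kappa\,\Lambda\big(x'-\gamma(z),\,g(z)\big)^{-\frac1{p-1}}\quad\text{as }x\to0.$$

**Remark.** The condition on $p$ follows from (1.3), and it is void for $l\le2$. It is used only to quote Proposition 3.2.

This answers the existence question completely.

**Corollary 2 (All behaviors occur at an isolated point).** *Under (1.3), each of the behaviors (1.4) and (1.5) is achieved by a positive solution which blows up only at the origin. For (1.5), this holds for every $p>1$.*

*Proof.* For (1.5), take $l=0$ and $g=\frac{p-1}\kappa B+|x|^{m+2}$. For (1.4) with $l<N$, take $g=|z|^4$ and $\gamma=0$. The case $l=N$ is in [2, 14]. ∎

At flat points, Theorem 1 has a converse.

**Theorem 3 (Profiles at flat blow-up points).** *Assume (1.3), and let $u\ge0$ be a solution of (1.1) obeying (1.5). Set $v=u^{1-p}/(p-1)$ and $r=(|x|^2+T-t)^{1/2}$.*

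*(i) For every integer $K\ge4$, there is a polynomial $P_K=O(|x|^4)$ such that, near $(0,T)$,*
$$|v(x,t)-(T-t)-P_K(x)|\le C\big(r^{1/4}v(x,t)+r^K\big).$$

*(ii) Suppose that the origin is an isolated blow-up point, and that $u(x,T)\le C|x|^{-k}$ near it for some $k$. Then items (ii) and (iii) of Theorem 1 hold with $l=0$ and a polynomial $g$ satisfying (1.7).*

Thus, up to equivalence, the final profiles of at most power growth at isolated flat points are exactly the functions $\kappa g^{-1/(p-1)}$, where $g=O(|x|^4)$ is a polynomial which is positive for small $x\neq0$.

### 1.3. Examples and remaining questions

Theorem 1 contains the following cases.

- The profile (1.6) occurs for every $\delta>0$. Item (ii) then extends the intermediate profile of [17] to a full neighborhood of $(0,T)$.
- The arms of the cross may have arbitrary and different orders, as in $g=x_1^2x_2^2+x_1^{2j}+x_2^{2k}$ with $j,k\ge3$.
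- The profile may concentrate along a singular curve, as in $g=(x_1^2-x_2^3)^2+x_2^{100}$.
- For $N=2$ and $l=1$, the choice $\gamma=x_2^2$, $g=x_2^6$ gives a profile which is logarithmic across a parabola and flat along it.

Merle and Zaag [16] expanded $w$ to all orders at a flat point, in $L^q_\rho$ and on compact sets of $y$. Theorem 3(i) holds instead in a full neighborhood of $(0,T)$, and it does not require the point to be isolated.

Two questions are not settled here. We do not prove a converse in case (1.4) with $l<N$, and we do not know whether the power bound in Theorem 3(ii) is automatic.

The paper is organized as follows:

- Section 2 derives the profile formally;
- Section 3 presents the strategy and the basic tools;
- Section 4 constructs an approximate solution;
- Sections 5 and 6 prove Theorems 1 and 3;
- Section 7 contains two technical proofs.

## 2. Formal derivation of the profile

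Throughout the paper, we view functions as depending on $(x,\tau)$, and we write
$$\tau=T-t,\qquad a=\frac1{p-1},\qquad\beta=\frac p{p-1},\qquad r=(|x|^2+\tau)^{1/2},\qquad\bar r=\min(r,1).$$
For $u=\kappa v^{-a}>0$, equation (1.1) becomes
$$\partial_\tau v=1-\Delta v+\beta\frac{|\nabla v|^2}{v}.\tag{2.1}$$

The rest of this section is only motivation. Neglecting space derivatives gives $v=\sigma:=\tau+g(x)$. Inserting this into the right-hand side and integrating in $\sigma$ gives
$$v=\sigma-\sigma\Delta g+\beta|\nabla g|^2\log\sigma+\cdots.$$
Since $g$ is nonnegative and vanishes to order four, we have $|\nabla g|^2\le C|x|^2g$. Both corrections are therefore $O(r^2\sigma|\log\sigma|)$, uniformly in the direction of $x$. The lower bound in (1.7) gives $|\log\sigma|\le C|\log r|$, so the corrections are small.

The expansion should thus be ordered by the number of derivatives, and the zero set of $B$ plays no role. For $l\ge1$, the ODE solution $\kappa\sigma^{-a}$ will be replaced by an exact solution in $l$ space variables.

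## 3. Strategy of the proof and basic tools

We continue the expansion until the relative error is $O(r^{3L})$. We then remove the error by a contraction argument, in a space of functions vanishing to high order at $r=0$.

Correcting an ODE solution whose blow-up time depends on $x$ is a known device for wave equations; see Kichenassamy and Littman [12] and Cazenave, Martel and Zhao [3]. The idea of lifting the degeneracy of $B$ by higher order terms comes from [17].

Let $\mathcal H=-\partial_\tau-\Delta$ be the heat operator. "Near the origin" means for $r$ small and $\tau>0$. By *interior estimates at scale $\lambda$* at a point $(x_0,\tau_0)$, we mean the usual parabolic estimates on the cylinder
$$\{|x-x_0|\le\sqrt\lambda,\ 0\le\tau-\tau_0\le\lambda\},$$
rescaled to unit size. Since $\tau$ is reversed time, they hold at $(x_0,\tau_0)$ however small $\tau_0/\lambda$ is.

If $U>0$ and $E=\mathcal HU-U^p$, a direct computation gives
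$$\begin{gathered}(\mathcal H-pU^{p-1})(U^p\psi)=U^p(\mathcal H\psi-b\cdot\nabla\psi-V\psi),\\ b=2p\frac{\nabla U}U,\qquad V=p(p-1)\frac{|\nabla U|^2}{U^2}-p\frac EU.\end{gathered}\tag{3.1}$$
This identity removes the large potential $pU^{p-1}$. What remains will be a perturbation of $\mathcal H$, which we invert as follows.

**Proposition 3.1 (A weighted right inverse).** *Let $M\ge0$ be an integer and let $\eta>0$, with $\eta<\frac12$ if $M\ge1$. Let $0<T\le1$, let $d:\mathbb R^N\to[0,1]$ be $1$-Lipschitz with $d(0)=0$, and set $\omega=\tau+d(x)^2$. On $\mathbb R^N\times(0,T]$, define Banach spaces $Y$ and $X$ by the norms*
$$\|f\|_Y=\sup\bar r^{-M}\omega^{1+\eta}|f|,\qquad\|\psi\|_X=\sup\bar r^{-M}\omega^{\eta}\big(|\psi|+\omega^{1/2}|\nabla\psi|\big),$$
*where $f$ is measurable and $\psi,\nabla\psi$ are continuous. There are a linear map $\mathcal S:Y\to X$ and a constant $C_0=C_0(N,M,\eta)$ such that $\mathcal H\mathcal Sf=f$ in the sense of distributions, $\mathcal Sf(\cdot,T)$ is smooth, and*
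$$\|\mathcal Sf\|_X\le C_0\|f\|_Y,\qquad|\mathcal Sf(x,T)|\le C_0\|f\|_Y\,e^{-|x|^2/9}.$$

*Proof.* See Section 7.1. ∎

We will use it together with the obvious bound
$$\|b\cdot\nabla\psi+V\psi\|_Y\le\sup\big(\omega^{1/2}|b|+\omega|V|\big)\,\|\psi\|_X.\tag{3.2}$$

For the logarithmic directions, we need one known solution.

**Proposition 3.2 (The logarithmic solution).** *Let $l\ge1$ and $(l-2)p<l+2$. There is a positive solution $\mathcal U(\xi,\sigma)$ of $-\partial_\sigma\mathcal U=\Delta\mathcal U+\mathcal U^p$ on some strip $\mathbb R^l\times(0,\sigma_0)$, which obeys (1.4) in dimension $N=l$ and satisfies*
$$\mathcal U\sim\kappa\Lambda^{-a}\quad\text{as }(\xi,\sigma)\to0.\tag{3.3}$$

*Proof.* Take a positive, radially decreasing blow-up solution with decaying initial data, and let $\sigma$ be the time left before blow-up. In the region $\sigma\le|\xi|^2$, the equivalent (3.3) is proved by Souplet [18]. In the region $\sigma\ge|\xi|^2$, it is the convergence $w\to\kappa$.

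By radial symmetry, the only alternative to (1.4) with $l=N$ is (1.5) with $B=c|y|^m$. The final profile would then be equivalent to a pure power [19], contradicting (3.3). ∎

For $l=0$ we set $\mathcal U=\kappa\sigma^{-a}$.

## 4. Construction of an approximate solution

### 4.1. The linearized equation in the variables $(\xi,\sigma)$

For $\mu\in\mathbb R$, let $S^\mu$ be the set of smooth functions $W(\xi,\sigma)$, defined near the origin, such that
$$|\partial_\sigma^j\partial_\xi^\alpha W|\le C_{j,\alpha}\Lambda^{\mu-j-|\alpha|/2}\quad\text{for all }j,\alpha.$$
These classes decrease as $\mu$ increases, and $S^\mu S^{\mu'}\subset S^{\mu+\mu'}$.

The gradient of $\Lambda(\xi,0)^{1/2}$ tends to $0$ as $\xi\to0$. Hence, if $(\xi_0,\sigma_0)\to0$ and $\lambda=\Lambda(\xi_0,\sigma_0)$, then
$$\lambda^{-1}\Lambda(\xi_0+\sqrt\lambda\,y,\ \sigma_0+\lambda\theta)\to1+\theta$$
uniformly for $|y|\le1$ and $0\le\theta\le1$. By (3.3), the corresponding rescalings of $\mathcal U$ converge uniformly to $\kappa(1+\theta)^{-a}$. Interior estimates at scale $\lambda$ then give
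$$\mathcal U^k\in S^{-ak}\ \text{ for all }k\in\mathbb R,\qquad\Lambda^{1/2}\frac{|\nabla_\xi\mathcal U|}{\mathcal U}\to0\ \text{ as }(\xi,\sigma)\to0.\tag{4.1}$$

Set $\mathcal L=-\partial_\sigma-\Delta_\xi-p\,\mathcal U^{p-1}$.

**Lemma 4.1 (Solvability with an arbitrarily small loss).** *For every $\mu\in\mathbb R$, $F\in S^{\mu-1}$ and $\varepsilon>0$, there is $W\in S^{\mu-\varepsilon}$ such that $\mathcal LW=F$ near the origin.*

*Proof.* Write $W=\mathcal U^p\psi$, $\nu=\mu+ap$ and $f=\mathcal U^{-p}F\in S^{\nu-1}$. By (3.1), we need a solution $\psi\in S^{\nu-\varepsilon}$ of
$$(-\partial_\sigma-\Delta_\xi)\psi=b\cdot\nabla\psi+V\psi+f.$$
By (4.1), we have $b\in S^{-1/2}$, $V\in S^{-1}$ and $\Lambda^{1/2}|b|+\Lambda|V|\to0$.

If $l=0$, the equation is $\psi'=-f$. We integrate from $0$ if $\nu>0$, and from a fixed positive value of $\sigma$ otherwise.

Let $l\ge1$. The numbers $\frac M2-\eta$ allowed in Proposition 3.1 are dense in $\mathbb R$, so we can arrange that
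$$\nu-\varepsilon<\tfrac M2-\eta<\nu.$$
We use that proposition in dimension $l$, with $T$ small. We take $d$ radial, equal to $\Lambda(\xi,0)^{1/2}$ for $|\xi|\le T$ and constant for $|\xi|\ge T$. We replace $b,V,f$ by $0$ for $|\xi|>T$. For $|\xi|\le T$ we have
$$\omega=\Lambda\le|\xi|^2+\sigma\le C\Lambda|\log\Lambda|.$$
In particular $f\in Y$.

For small $T$, the supremum in (3.2) is at most $1/(2C_0)$. So $\psi=\mathcal S(b\cdot\nabla\psi+V\psi+f)$ has a solution in $X$. Near the origin,
$$|\psi|\le C(\Lambda|\log\Lambda|)^{M/2}\Lambda^{-\eta}\le C\Lambda^{\nu-\varepsilon}.$$
Interior estimates at scale $\Lambda$ give $\psi\in S^{\nu-\varepsilon}$. ∎

### 4.2. The gain from derivatives in $z$

We may assume that $L\ge4$ is an integer. From now on,
$$\xi=x'-\gamma(z),\qquad\sigma=\tau+g(z),\qquad\Lambda=\Lambda(\xi,\sigma).$$
Since $|x|\le C(|\xi|+|z|)$, condition (1.7) gives, near the origin,
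$$c\,r^L\le c'(\tau+|x|^L)\le\Lambda\le Cr^2.\tag{4.2}$$
On functions of $(\xi,\sigma,z)$, the heat operator acts as
$$\mathcal H=-\partial_\sigma-\Delta_\xi-\sum_qD_q^2,\qquad D_q=\partial_{z_q}+\partial_qg\,\partial_\sigma-\partial_q\gamma\cdot\nabla_\xi.$$

**Definition 4.2.** The class $\mathcal C_k^\mu$ consists of finite sums of terms $A(z)W(\xi,\sigma)$ of the following form. The function $A$ is a product of $i$ derivatives of $g$ and $j$ derivatives of components of $\gamma$, each of order at least one, and of total order $k$. The function $W$ belongs to $S^{\mu+\frac k2-i-\frac j2}$.

It follows from the definition that
$$D_q\,\mathcal C_k^\mu\subset\mathcal C_{k+1}^{\mu-1/2},\qquad\nabla_\xi\,\mathcal C_k^\mu\subset\mathcal C_k^{\mu-1/2},\qquad\mathcal C_k^\mu\,\mathcal C_{k'}^{\mu'}\subset\mathcal C_{k+k'}^{\mu+\mu'}.\tag{4.3}$$

**Lemma 4.3 (Each derivative gains $r^{1/2}$).** *Every $F\in\mathcal C_k^\mu$ satisfies $|F|\le Cr^{k/2}\Lambda^\mu$ near the origin.*

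*Proof.* It suffices to show that, for $|\alpha|\ge1$,
$$|\partial^\alpha g|\,\Lambda^{\frac{|\alpha|}2-1}+|\partial^\alpha\gamma|\,\Lambda^{\frac{|\alpha|-1}2}\le Cr^{\frac{|\alpha|}2}.$$
For $\gamma$, and for $g$ when $|\alpha|\ge2$, this follows from $\Lambda\le Cr^2$, $\nabla\gamma=O(|z|)$ and $\partial^\alpha g=O(|z|^{(4-|\alpha|)_+})$.

For $\nabla g$, we use the argument of Glaeser's inequality [10]. Let $z\neq0$, and set $h=g(z)^{1/2}/|z|\le C|z|$. Taylor's formula in the direction opposite to $\nabla g(z)$ gives
$$0\le g(z)-h|\nabla g(z)|+C|z|^2h^2.$$
Hence $|\nabla g|\le C|z|g^{1/2}\le Cr\Lambda^{1/2}$. ∎

### 4.3. The approximate solution

When $l=0$, let $m\le L$ be the order of vanishing of $g$, and let $B$ be as in Theorem 1(i).

**Proposition 4.4 (An approximate solution of high order).** *There is a smooth positive function $U$, defined near the origin, with the following properties.*

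*(i) $U=\mathcal U(\xi,\sigma)(1+O(r^{3/4}))$, and $\Lambda^{1/2}|\nabla U|/U\to0$ as $r\to0$. Each derivative of $U$ is bounded where $r$ is bounded below.*

*(ii) $|\mathcal HU-U^p|\le Cr^{3L}U^p$.*

*(iii) Uniformly for $|y|\le s$, as $\tau\to0$,*
$$\tau^aU=\begin{cases}\tau^a\,\mathcal U(x',\tau)+O(\tau^{1/4})&\text{if }l\ge1,\\[2pt] \kappa-\tau^{\frac m2-1}(e^{-\Delta}B)(y)+O(\tau^{\frac m2-\frac34})&\text{if }l=0.\end{cases}$$

*Proof.* Set $n=3L$ and $\varepsilon=\frac1{8L(n+1)}$.

**Step 1: The correctors.** Let $U_0=\mathcal U$. For $1\le k\le n$, we construct $U_k\in\mathcal C_{2k}^{-a-(2k-1)\varepsilon}$ such that
$$\mathcal LU_k=\sum_qD_q^2U_{k-1}+\sum_{e=2}^k\binom pe\,\mathcal U^{p-e}\sum_{\substack{k_1+\dots+k_e=k\\k_1,\dots,k_e\ge1}}U_{k_1}\cdots U_{k_e}.\tag{4.4}$$
By induction, (4.1), (4.3) and the identity $ap=a+1$, the right-hand side belongs to $\mathcal C_{2k}^{-a-1-(2k-2)\varepsilon}$. The operator $\mathcal L$ commutes with multiplication by functions of $z$. So Lemma 4.1, applied to each term, provides $U_k$. We set $U=U_0+\dots+U_n$.

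When $l=0$, we specify this choice for the terms with exactly one factor of $g$, that is, with $i=1$ in Definition 4.2. Such terms on the right of (4.4) come only from $\Delta g\,\mathcal U'$ if $k=1$. If $k\ge2$, they come only from $\Delta_z$ acting on the coefficients of the corresponding terms of $U_{k-1}$. Since $\mathcal L(\mathcal U'\psi)=-\mathcal U'\psi'$, we may take the part of $U_k$ with $i=1$ to be
$$\frac{(-\sigma)^k}{k!}\,\Delta^kg\ \mathcal U'(\sigma)\in\mathcal C_{2k}^{-a}.\tag{4.5}$$

**Step 2: Proof of (i) and (ii).** Set $\zeta=r\Lambda^{-2\varepsilon}$. By (4.2), we have $\zeta^k\le Cr^{k-1/4}$ for $1\le k\le n+1$. Lemma 4.3 and (4.3) give
$$|U_k|+\Lambda^{1/2}|\nabla U_k|\le C\zeta^k\mathcal U\quad(k\ge1),\qquad\Lambda^{1/2}|D_qU_0|\le Cr^{1/2}\mathcal U.$$
Together with (4.1) and (4.2), this proves (i).

Expand $U^p$ around $\mathcal U$ by Taylor's formula, and give $U_k$ the weight $k$. By (4.4), all the terms of weight at most $n$ cancel in $\mathcal HU-U^p$. Therefore
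$$\mathcal HU-U^p=-\sum_qD_q^2U_n+O(\zeta^{n+1}\mathcal U^p)=O(\zeta^{n+1}\mathcal U^p),$$
where we applied Lemma 4.3 to $D_q^2U_n\in\mathcal C_{2n+2}^{-a-1-2n\varepsilon}$. This proves (ii).

**Step 3: Proof of (iii).** Let $|y|\le s$, so that $r\le2s\sqrt\tau$.

If $l\ge1$, then $|\xi-x'|\le Cs^2\tau$ and $0\le\sigma-\tau\le Cs^4\tau^2$. The claim follows from (i) and $\mathcal U\in S^{-a}$.

If $l=0$, then $\sigma\sim\tau$, and for each multi-index $\alpha$, including $\alpha=0$,
$$|\partial^\alpha g|\,\sigma^{\frac{|\alpha|}2-1}\le C_\alpha s^m\tau^{\frac m2-1}.$$
The terms with $i\ge2$ therefore contribute $O(s^{2m}\tau^{m-2-2n\varepsilon})$ to $\tau^aU$. This is $O(\tau^{\frac m2-\frac34})$, since $m\ge4$ and $2n\varepsilon\le\frac1{16}$. The same bound covers the errors made in linearizing $\mathcal U(\tau+g)$ and in replacing $\sigma$ by $\tau$ in (4.5). Hence
$$\tau^aU=\kappa-\frac{a\kappa}\tau\sum_{k=0}^n\frac{(-\tau)^k}{k!}\Delta^kg+O(\tau^{\frac m2-\frac34}).$$
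Since $n\ge m$, the sum equals
$$\tfrac{p-1}\kappa\,\tau^{m/2}(e^{-\Delta}B)(y)+O\big(s^{m+1}\tau^{(m+1)/2}\big).$$
This proves (iii). ∎

## 5. Proof of the existence result

*Proof of Theorem 1.* We proceed in three steps. All constants are independent of $T$.

**Step 1: A global approximate solution.** Fix a small $r_0>0$ such that Proposition 4.4 applies for $|x|\le2r_0$ and $\tau\le r_0^2$. Let $\chi(x)$ be a smooth cut-off with values in $[0,1]$, equal to $1$ for $|x|\le r_0$ and supported in $\{|x|<2r_0\}$. For $0<\tau\le T\le r_0^2$, set
$$\bar U=\chi U+(1-\chi)e^{-|x|^2/10},\qquad\Theta=\chi U^p+1-\chi,\qquad E=\mathcal H\bar U-\bar U^p.$$
For $|x|\ge r_0$, the functions $\bar U,\Theta,1/\Theta$ and their derivatives are bounded, and $\bar U\ge ce^{-|x|^2/10}$.

The function $u=\bar U+\Theta\psi$ solves (1.1) if and only if
$$\mathcal H\psi=b\cdot\nabla\psi+V\psi+\mathcal N(\psi)-E/\Theta,\tag{5.1}$$
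where
$$b=\frac{2\nabla\Theta}\Theta,\qquad V=p\bar U^{p-1}-\frac{\mathcal H\Theta}\Theta,\qquad\mathcal N(\psi)=\frac{|u|^{p-1}u-\bar U^p-p\bar U^{p-1}\Theta\psi}\Theta.$$
For $|x|\le r_0$, the coefficients $b$ and $V$ are those of (3.1). By Proposition 4.4,
$$\Lambda^{1/2}|b|+\Lambda|V|\to0\ \text{ as }r\to0,\qquad|E/\Theta|\le C\bar r^{3L}\ \text{ everywhere}.\tag{5.2}$$
Moreover, $b$ and $V$ are bounded where $r$ is bounded below.

**Step 2: The fixed point.** We use Proposition 3.1 with
$$M=3L,\qquad\eta=\tfrac14,\qquad d(x)=\min(|x|^{L/2},\sqrt T).$$
The function $d$ is $1$-Lipschitz for small $T$. By (4.2),
$$cT\bar r^L\le\omega\le2T,\qquad\omega\le C\Lambda\ \text{ for }|x|\le r_0.\tag{5.3}$$
We use $\omega\le C\Lambda$ for small $r$, and $\omega\le2T$ elsewhere. Then (5.2) gives
$$\sup\big(\omega^{1/2}|b|+\omega|V|\big)\to0\ \text{ as }T\to0,\qquad\|E/\Theta\|_Y\le CT^{5/4}.\tag{5.4}$$

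Let $\|\psi\|_X\le T$. By (5.3), $|\psi|\le CT^{3/4}\bar r^{2L}$. For $|x|\le r_0$ we have $U^{p-1}\le C/\Lambda\le Cr^{-L}$. Hence
$$|\Theta\psi|\le CT^{3/4}r^LU\ \text{ for }|x|\le r_0,\qquad|\Theta\psi|\le C\ \text{ for }|x|\ge r_0.\tag{5.5}$$
Now $\partial_\psi\mathcal N=p(|u|^{p-1}-\bar U^{p-1})$. By (5.5), this is $O(T^{3/4}/\Lambda)$ in the first region and $O(1)$ in the second. By (5.3), it is $O(T^{3/4}/\omega)$ in both. So, on the ball $\|\psi\|_X\le T$,
$$\|\mathcal N(\psi_1)-\mathcal N(\psi_2)\|_Y\le CT^{3/4}\|\psi_1-\psi_2\|_X,\qquad\mathcal N(0)=0.$$

By this estimate, (3.2) and (5.4), the map
$$\psi\mapsto\mathcal S\big(b\cdot\nabla\psi+V\psi+\mathcal N(\psi)-E/\Theta\big)$$
is a contraction of that ball into itself when $T$ is small. Its fixed point solves (5.1). Moreover, $\psi(\cdot,T)$ is smooth, and $|\psi(x,T)|\le CTe^{-|x|^2/9}$.

**Step 3: Conclusion.** The function $u=\bar U+\Theta\psi$ is continuous and bounded on $\mathbb R^N\times[0,T']$ for each $T'<T$, in the original time $t$. It solves (1.1) in the sense of distributions, so it is the classical solution with its initial data.

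These data are smooth and have Gaussian decay. For small $T$ they are positive: for $|x|\le r_0$ by (5.5), and elsewhere by the bound on $\psi(\cdot,T)$. Hence $u>0$ by the maximum principle.

By (5.5), Proposition 4.4(i) and (3.3), we have $u\sim\kappa\Lambda^{-a}$ as $r\to0$. This is item (ii), and it shows that $u$ blows up at $(0,T)$. Outside any neighborhood of $x=0$, the solution is bounded. There is thus no other blow-up point, and $u(x,T)$ exists by parabolic regularity. Item (iii) follows by letting $t\to T$ in item (ii).

Finally, for $|y|\le s$, estimate (5.5) gives $w=\tau^aU+O(s^L\tau^{L/2})$. Since $L\ge4$, and $L\ge m$ when $l=0$, the function $w$ has the expansion of Proposition 4.4(iii). The region $|y|\ge s$ contributes $O(e^{-cs^2})$ in $L^2_\rho$, because $w$ and $\tau^a\mathcal U$ are bounded. Item (i) follows, using Proposition 3.2 when $l\ge1$. ∎

## 6. Proof of the converse

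In this section, $u$ is as in Theorem 3, so that $v$ solves (2.1). We reverse the expansion of Section 2. From $v$ and its derivatives, we build a quantity which is independent of $\tau$ up to a high order error.

We use the following ODE localization theorem of Merle and Zaag [15, Theorem 1.7]; see also [17, Section 6.3]. Under (1.3), for every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$|\Delta u|\le\varepsilon u^p+C_\varepsilon\quad\text{on }\mathbb R^N\times[T/2,T).\tag{6.1}$$
It has the following standard consequence.

**Lemma 6.1 (Qualitative flatness).** *As $r\to0$, we have $v\to0$, $\partial_\tau v\to1$, and $v^{\frac k2-1}|D^kv|\to0$ for each $k\ge1$.*

*Proof.* See Section 7.2. ∎

In particular, near the origin,
$$\tfrac12\le\partial_\tau v\le2,\qquad|\nabla\sqrt v|\le1,\qquad\tfrac\tau2\le v\le Cr^2.\tag{6.2}$$
We write $F\lesssim G$ if, for every $\eta>0$, the inequality $F\le C_\eta\tau^{-\eta}G$ holds near the origin.

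### 6.1. A gain for each derivative

**Proposition 6.2 (Quantitative flatness).** *For every $k\ge1$, we have $|D^kv|\lesssim r^{k/4}v^{1-k/2}$.*

*Proof.* **Step 1: An upper bound on the Hessian.** Set
$$b=-2\beta\frac{\nabla v}v,\qquad V=\beta\frac{|\nabla v|^2}{v^2}.$$
By Lemma 6.1, $\tau^{1/2}|b|+\tau V\to0$. For a unit vector $e$, differentiating (2.1) twice shows that $f=\partial_e^2v$ satisfies
$$\mathcal Hf=b\cdot\nabla f+Vf-\frac{2\beta}v\Big|\nabla\partial_ev-\frac{\partial_ev}v\nabla v\Big|^2\le b\cdot\nabla f+Vf.$$

Given $\eta\in(0,1)$, choose a cylinder $\{|x|\le r_1,\ 0<\tau\le r_1^2\}$ on which $D^2v$ is bounded and $\tau^{1/2}|b|+\tau V\le\eta/6$. The function $\bar f=Ar^2\tau^{-\eta}$ satisfies
$$\mathcal H\bar f-b\cdot\nabla\bar f-V\bar f\ge A\tau^{-\eta}\Big(\frac{\eta r^2}{2\tau}-2N-1\Big).$$
It is therefore a supersolution where $r^2\ge R\tau$, with $R=(4N+2)/\eta$.

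By (1.5) and parabolic regularity, $w-\kappa=O(e^{-s})$ in $C^2_{\rm loc}$. Since $v=a\tau w^{1-p}$, this gives $|D^2v|\le C\tau$ where $r^2\le R\tau$. For large $A$, we thus have $f\le\bar f$ in that region, and also on $\{|x|=r_1\}$ and $\{\tau=r_1^2\}$. The maximum principle gives
$$\partial_e^2v\lesssim r^2,$$
uniformly in $e$.

**Step 2: A first gain for all derivatives.** Let $h=(v/r)^{1/2}\le Cr^{1/2}$. On the ball of center $x$ and radius $h$, Step 1 bounds $\partial_e^2v$ from above by $C_\eta\tau^{-\eta}r$. Since $v>0$, Taylor's formula gives
$$0\le v-h|\nabla v|+C_\eta\tau^{-\eta}rh^2.$$
Hence $|\nabla v|\lesssim(rv)^{1/2}$.

Each $f=\partial_iv$ solves $\mathcal Hf=b\cdot\nabla f+Vf$. On the cylinder at scale $v(x_0,\tau_0)$, the function $v$ is comparable to $v(x_0,\tau_0)$, and $r\le Cr(x_0,\tau_0)$. By Lemma 6.1, each derivative of the rescaled coefficients is bounded. Interior estimates give $|D^kv|\lesssim r^{1/2}v^{1-k/2}$ for all $k\ge1$. This implies the case $j=2$ of
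$$|D^kv|\lesssim r^{\min(j,k)/4}\,v^{1-k/2}\quad\text{for all }k\ge1.\tag{$H_j$}$$

**Step 3: Induction.** Assume $(H_j)$ with $j\ge2$. To prove $(H_{j+1})$, it suffices to consider $f=\partial^\alpha v$ with $|\alpha|=k\ge j+1$. Set $\lambda=(j+1)/4$.

By (2.1), $\mathcal Hf$ is a linear combination of terms
$$v^{1-i}\,\partial^{\alpha_1}v\cdots\partial^{\alpha_i}v,\qquad i\ge2,\quad|\alpha_q|\ge1,\quad\sum_q|\alpha_q|=k+2.$$
In each of them, $\sum_q\min(j,|\alpha_q|)\ge j+1$. Hence $|\mathcal Hf|\lesssim r^\lambda v^{-k/2}$.

Fix $\eta$, and let $\chi(x)$ be a cut-off with small support, equal to $1$ near $0$. Then
$$|\mathcal H(\chi f)|\le C\tau^{-\eta}r^\lambda v^{-k/2}.$$
Indeed, $r$ is bounded below on the support of $\nabla\chi$, and $|f|+|\nabla f|\le Cv^{-k/2}$ by Lemma 6.1.

By (6.2), $v$ is comparable to $\omega=\tau+d^2$, where $d=v(\cdot,0^+)^{1/2}$. We extend $d$ from a small ball as a $1$-Lipschitz function with values in $[0,1]$. Duhamel's formula from a fixed small value of $\tau$, together with the kernel estimate (7.1) below, gives
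$$|f|\le C+C\tau^{-\eta}\int_0^\infty(r+\sqrt h)^\lambda(v+h)^{-k/2}\,dh\le C\tau^{-\eta}r^\lambda v^{1-k/2}.$$
In the last step we used $v\le Cr^2$ and $\frac k2-1>\frac k8\ge\frac\lambda2$, which holds because $k\ge3$. This proves $(H_{j+1})$, and the proposition follows. ∎

### 6.2. An almost conserved quantity

*Proof of Theorem 3.* **Step 1: Construction.** Let $\mathcal A_k^\mu$ be the linear span of the formal expressions
$$v^{\mu+\frac k2-i}(\log v)^j\,\partial^{\alpha_1}v\cdots\partial^{\alpha_i}v,\qquad i,j\ge0,\quad|\alpha_q|\ge1,\quad\sum_q|\alpha_q|=k.$$
Under multiplication, both indices add. A space derivative maps $\mathcal A_k^\mu$ into $\mathcal A_{k+1}^{\mu-1/2}$. By Proposition 6.2 and (6.2),
$$|F|\lesssim r^{k/4}v^\mu\quad\text{for }F\in\mathcal A_k^\mu.\tag{6.3}$$

Equation (2.1) reads $\partial_\tau v=1+\mathcal R$, with $\mathcal R\in\mathcal A_2^0$. For $\Sigma\in\mathcal A_k^1$, the chain rule gives
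$$\partial_\tau\Sigma=\partial_v\Sigma+\mathcal D\Sigma,\qquad\mathcal D\Sigma=\sum_{|\alpha|\ge0}\frac{\partial\Sigma}{\partial(\partial^\alpha v)}\,\partial^\alpha\mathcal R\in\mathcal A_{k+2}^0.$$
Here $\partial_v$ is the partial derivative with respect to the undifferentiated variable $v$. The map $\partial_v:\mathcal A_k^1\to\mathcal A_k^0$ is onto, because $v^e(\log v)^j$ has a primitive which is a combination of terms $v^{e+1}(\log v)^{j'}$.

Starting from $\Sigma_0=v$, we can therefore choose $\Sigma_k\in\mathcal A_{2k}^1$ such that $\partial_v\Sigma_k=-\mathcal D\Sigma_{k-1}$. Set
$$P=\Sigma_0+\dots+\Sigma_{2K}-\tau,\qquad\text{so that}\qquad\partial_\tau P=\mathcal D\Sigma_{2K}\in\mathcal A_{4K+2}^0.$$

In the region $\Omega=\{\tau\ge|x|^K\}$ we have $\tau\ge cr^K$. We apply (6.3) with $\eta=1/(4K)$. In $\Omega$, near the origin, this gives
$$|v-\tau-P|\le Cr^{1/4}v,\qquad|D^k\partial_\tau P|\le Cr^K\tau^{-k/2}\quad(0\le k\le K).\tag{6.4}$$

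**Step 2: The polynomial.** In the smaller region $\{|x|^2\le\tau\}$, estimate (6.4) gives $|D^k\partial_\tau P|\le C\tau^{(K-k)/2}$. Integrating in $\tau$ from a fixed positive value, we find that $D^KP$ is bounded there. We also find that, for $k<K$, the derivative $D^kP(0,\tau)$ has a limit as $\tau\to0$, with error $O(\tau^{(K-k)/2})$.

Let $P_K$ be the polynomial of degree less than $K$ whose derivatives at $0$ are these limits. Taylor's formula gives
$$|P(x,\tau)-P_K(x)|\le C\tau^{K/2}\quad\text{for }|x|^2\le\tau.$$
For $|x|^K\le\tau\le|x|^2$, we integrate the bound $|\partial_\tau P|\le C|x|^K$ from the time $|x|^2$. Thus $|P-P_K|\le Cr^K$ in $\Omega$. With (6.4), this proves the inequality of item (i) in $\Omega$.

If $\tau<|x|^K$, replacing $\tau$ by $|x|^K$ changes both $\tau$ and $v$ by $O(|x|^K)$, thanks to (6.2). So the inequality holds there as well.

**Step 3: Conclusion.** Letting $\tau\to0$, we get
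$$P_K(x)=v(x,0^+)\big(1+O(|x|^{1/4})\big)+O(|x|^K).$$
Since $\nabla\sqrt v\to0$, we have $0\le v(x,0^+)=o(|x|^2)$. So $P_K$ has no term of degree at most two. Its cubic part is nonnegative, hence zero. This completes item (i).

Under the assumption of item (ii), we have $v(x,0^+)\ge c|x|^L$ for some $L\ge4$. By (6.2), $v\ge cr^L$. Taking $K>L$ in item (i) gives $v\sim\tau+P_K$ as $r\to0$, and $P_K\ge c'|x|^L$ for small $x$. The polynomial $g=P_K$ has the required properties. ∎

## 7. Proof of the technical details

### 7.1. The weighted right inverse

We subtract a Taylor polynomial from the heat kernel, as in the classical proofs of pointwise Schauder estimates. In similarity variables, this amounts to removing finitely many Hermite modes, as in [2].

*Proof of Proposition 3.1.* Let $G(x,h)$ be the heat kernel, let $\|f\|_Y\le1$, and set
$$\psi_0(x,\tau)=\int_\tau^T\!\!\int\Gamma\,f(x_1,\tau_1)\,dx_1\,d\tau_1,\qquad\Gamma=G(x-x_1,\tau_1-\tau).$$
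Since $f$ is bounded away from $\tau=0$, the functions $\psi_0$ and $\nabla\psi_0$ are continuous. Moreover, $\mathcal H\psi_0=f$ and $\psi_0(\cdot,T)=0$. Note that $\tau\le\omega\le\min(r^2,2)$.

**Step 1: A kernel estimate.** Let $h=\tau_1-\tau>0$ and $Z=|x-x_1|/\sqrt h$. Denote by $r_1,\omega_1$ the values of $r,\omega$ at $(x_1,\tau_1)$. Since $d$ is $1$-Lipschitz and $h\le\omega_1$,
$$\omega+h=\tau_1+d(x)^2\le2(1+Z^2)\,\omega_1,\qquad r_1\le(1+Z)(r+\sqrt h).$$
The Gaussian absorbs powers of $1+Z$. Hence, for $j\in\{0,1\}$ and $\lambda,\mu\ge0$,
$$\int|\nabla^j\Gamma|\,r_1^\lambda\,\omega_1^{-\mu}\,dx_1\le Ch^{-j/2}(r+\sqrt h)^\lambda(\omega+h)^{-\mu}.\tag{7.1}$$
Taking $\lambda=0$ and $\mu=1+\eta$, and integrating in $h$, we obtain
$$|\psi_0|+\omega^{1/2}|\nabla\psi_0|\le C\omega^{-\eta}.\tag{7.2}$$
If $M=0$, we take $\mathcal Sf=\psi_0$. From now on $M\ge1$.

**Step 2: Subtraction of a caloric polynomial.** Let $\Gamma_M$ be the Taylor polynomial of $\Gamma$ in $(x,\tau)$ at $(0,0)$, made of the monomials $x^\alpha\tau^j$ of parabolic degree $k=|\alpha|+2j<M$. It is annihilated by $\mathcal H$. Its coefficients of degree $k$ are $O(\tau_1^{-(N+k)/2}e^{-|x_1|^2/8\tau_1})$.

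We have $|f(x_1,\tau_1)|\le r_1^M\tau_1^{-1-\eta}$ and $\eta<\frac12$. Therefore
$$H=\int_0^T\!\!\int\Gamma_Mf\,dx_1\,d\tau_1$$
is a polynomial with bounded coefficients, and $\mathcal HH=0$.

Let $r\le1$. We split $\psi_0-H$ into three parts, where all integrals are restricted to $\tau_1\le T$:
$$\psi_0-H=\iint_{\tau_1>4r^2}(\Gamma-\Gamma_M)f\ -\iint_{\tau_1<4r^2}\Gamma_Mf\ +\iint_{\tau<\tau_1<4r^2}\Gamma f.$$
The gradient has the same splitting, with $\nabla$ applied to the kernels.

- For $\tau_1>4r^2$, scaling and Taylor's formula give
$$|\Gamma-\Gamma_M|+r|\nabla(\Gamma-\Gamma_M)|\le Cr^M\tau_1^{-(N+M)/2}e^{-|x_1|^2/8\tau_1}.$$
The first part is thus at most $Cr^M\int_{4r^2}^\infty\tau_1^{-1-\eta}d\tau_1\le Cr^{M-2\eta}$.
- The second part is at most $C\sum_{k<M}r^k\int_0^{4r^2}\tau_1^{\frac{M-k}2-1-\eta}d\tau_1\le Cr^{M-2\eta}$. For these two parts, the gradient obeys the same bound divided by $r$.
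- In the third part, $h\le4r^2$. By (7.1) with $\lambda=M$, it is $O(r^M\omega^{-\eta})$, and the corresponding part of the gradient is $O(r^M\omega^{-\eta-1/2})$.

Since $\omega\le r^2$, we conclude that
$$|\psi_0-H|+\omega^{1/2}|\nabla(\psi_0-H)|\le Cr^M\omega^{-\eta}\quad\text{for }r\le1.\tag{7.3}$$

**Step 3: Replacement by a decaying function.** Consider the solutions of $\mathcal H\tilde H=0$ of the form
$$\tilde H=\sum_{|\alpha|<M}c_\alpha\,\partial^\alpha G(x,2-\tau).$$
At $\tau=0$, they give all the products of $e^{-|x|^2/8}$ with a polynomial of degree less than $M$. So there is a unique choice of the $c_\alpha$ such that $(\tilde H-H)(x,0)=O(|x|^M)$. These coefficients are bounded and depend linearly on $f$.

Since $\partial_\tau=-\Delta$ on $\tilde H-H$, all its Taylor coefficients of parabolic degree less than $M$ vanish. Hence
$$|\tilde H-H|+r|\nabla(\tilde H-H)|\le Cr^M\ \text{ for }r\le1,\qquad|\tilde H|+|\nabla\tilde H|\le Ce^{-|x|^2/9}\ \text{ everywhere}.$$
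By (7.2) and (7.3), the function $\mathcal Sf=\psi_0-\tilde H$ has all the required properties. ∎

### 7.2. Qualitative flatness

*Proof of Lemma 6.1.* By (6.1), $\partial_tu>0$ wherever $u$ exceeds a fixed constant. So a large lower bound for $u$ on a ball, valid at one time, persists up to time $T$. Since $u(0,t)\to\infty$, this gives $v\to0$ as $r\to0$. Using (6.1) again, $\partial_\tau v=\partial_tu/u^p\to1$.

Take any sequence of points $(x_0,\tau_0)\to0$. Set $v_0=v(x_0,\tau_0)$ and
$$\tilde v(y,\theta)=v_0^{-1}\,v(x_0+\sqrt{v_0}\,y,\ \tau_0+v_0\theta),\qquad\tilde u=\kappa\tilde v^{-a}.$$
Then $\tilde u$ solves the same equation as $u$, and $\tilde v(0,0)=1$. Also, $\partial_\theta\tilde v\to1$ locally uniformly on $\mathbb R^N\times[0,\infty)$. In particular, $\tilde u\le C\theta^{-a}$ on any compact set, far enough along the sequence.

By parabolic compactness, a subsequence of $\tilde u$ converges in $C^\infty_{\rm loc}(\{\theta>0\})$. By (6.1), the limit is harmonic in $y$. Being nonnegative, it is independent of $y$. Since $\tilde v(0,\theta)\to1+\theta$, it follows that $\tilde v\to1+\theta$ locally uniformly for $\theta>0$.

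Because $\partial_\theta\tilde v\to1$, this convergence is locally uniform up to $\theta=0$. Interior estimates then give $D_y^k\tilde v(0,0)\to0$ for each $k\ge1$, which is the claim. ∎
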